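\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\stab}{\operatorname{Stab}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\st}{\operatorname{st}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

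\begin{document}

\title{Virtual specialness of cube complexes with finite stature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact cube complex that splits as a graph of virtually special cube complexes. We prove that $X$ is virtually special if and only if $\pi_1X$ has finite stature with respect to its vertex groups. More generally, for any compact nonpositively curved cube complex, virtual specialness is equivalent to finite stature of the hyperplane subgroups, and also to their separability. No hyperbolicity is assumed. This proves two conjectures of Huang and Wise and answers a question going back to Haglund and Wise.
\end{abstract}

\maketitle

\section{Introduction}
A nonpositively curved cube complex is \emph{special} if its hyperplanes avoid four forbidden configurations (see Definition~\ref{def:special}), and \emph{virtually special} if it has a special finite cover. These notions are due to Haglund and Wise \cite{HW08}. Agol proved that a compact nonpositively curved cube complex with hyperbolic fundamental group is virtually special \cite{Agol}. Without hyperbolicity this already fails for graphs of graphs \cite{Wise07}.

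Answering a question raised by Douba and Tsouvalas \cite{DT}, Li recently proved that the double of a virtually compact special hyperbolic group along a quasiconvex subgroup is virtually compact special. This is deduced from the following combination theorem.

\begin{thm}[{\cite[Theorem 1.4]{LiDouble}}]\label{thm:Li}
Let $X$ be the total space of a finite graph of compact virtually special cube complexes. If the two attaching maps of each edge space differ by an isomorphism of the adjacent vertex spaces, then $X$ is virtually special.
\end{thm}

We replace the symmetry assumption by a necessary and sufficient condition. Following Huang and Wise \cite{HuW19}, a group $G$ has \emph{finite stature} with respect to a collection of subgroups if, for each member $H$, the infinite subgroups obtained by intersecting $H$ with any number of conjugates of members lie in finitely many $H$-conjugacy classes.

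\begin{thm}\label{thm:graph}
Let $X$ be a compact cube complex that splits as a graph of virtually special cube complexes, with Bass--Serre tree $\cT$. The following are equivalent.
\begin{enumerate}
\item $X$ is virtually special.
\item $\pi_1X$ has finite stature with respect to the vertex groups.
\item The pointwise stabilizers of any increasing sequence of finite subtrees of $\cT$ are eventually constant.
\end{enumerate}
\end{thm}

Huang and Wise proved the equivalence of (1) and (2) when the vertex groups are hyperbolic, and conjectured it in general \cite[Theorem 1.4 and Conjecture 1.5]{HuW24}. Theorem~\ref{thm:Li} is a special case of Theorem~\ref{thm:graph} (see Remark~\ref{rmk:Li}). So is the following.

\begin{cor}\label{cor:malnormal}
Let $X$ be as in Theorem~\ref{thm:graph}. If the edge groups have finite height in $\pi_1X$, for instance if they are malnormal, then $X$ is virtually special.
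\end{cor}

Thus the hyperbolicity hypothesis can be deleted from the Malnormal Combination Theorem \cite[Theorem 8.2]{HW12}. Li has also verified finite stature for splittings with cyclonormal edges \cite[Theorem 1.3]{LiCyc}, so Theorem~\ref{thm:graph} confirms \cite[Conjecture 1.4]{LiCyc}.

These results follow from our main theorem, which does not assume a splitting. A \emph{hyperplane subgroup} of $\pi_1X$ is the stabilizer of a hyperplane of the universal cover.

\begin{thm}\label{thm:main}
Let $X$ be a compact connected nonpositively curved cube complex. The following are equivalent.
\begin{enumerate}
\item $X$ is virtually special.
\item Every hyperplane subgroup is separable in $\pi_1X$.
\item $\pi_1X$ has finite stature with respect to the hyperplane subgroups.
\item For every sequence $H_1,H_2,\dots$ of hyperplane subgroups, the sequence $H_1\cap\dots\cap H_i$ is eventually constant.
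\end{enumerate}
\end{thm}

The equivalence of (1) and (3) is \cite[Conjecture 1.6]{HuW24}. Whether (2) implies (1) is a problem dating from \cite{HW08}, whose criterion also requires separability of double cosets. It was known for $\mathcal{VH}$-complexes, in the hyperbolic case \cite{HW12}, in a relatively hyperbolic setting \cite{Wise21}, and for splittings with hyperbolic vertex groups; see \cite[Corollary 1.7]{HuW24} and the discussion before it. We also obtain a characterization in terms of doubles.

\begin{cor}\label{cor:double}
Let $X$ be as in Theorem~\ref{thm:main} and let $G=\pi_1X$. Then $X$ is virtually special if and only if $G*_HG$ is residually finite for every hyperplane subgroup $H$.
\end{cor}

As in \cite{HuW19,HuW24}, we kill finite index subgroups of the intersections of hyperplane subgroups, starting with the smallest. Those papers use the Malnormal Special Quotient Theorem, which requires hyperbolicity. We use instead a small cancellation theorem that allows nested and commuting relators (Theorem~\ref{thm:lift}), and a construction of relators to which it applies (Proposition~\ref{prop:exist}). Once enough has been killed, the next intersection becomes hyperbolic and cubulated (Proposition~\ref{prop:hyp}), and Agol's theorem allows the induction to continue.

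\subsection*{Structure of the paper}
Sections~\ref{sec:cat} and~\ref{sec:special} contain background on $\CAT(0)$ and special cube complexes. In Section~\ref{sec:chain} we study condition (4) of Theorem~\ref{thm:main}. The three ingredients above are proved in Sections~\ref{sec:fill}, \ref{sec:exist} and~\ref{sec:hyp}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main} and Theorem~\ref{thm:graph} in Section~\ref{sec:graph}. Section~\ref{sec:double} returns to doubles.

\section{$\CAT(0)$ cube complexes}\label{sec:cat}
We refer to \cite{Wise21,BHS,HS} for the standard facts recalled here. Let $Y$ be a $\CAT(0)$ cube complex. Paths and geodesics are combinatorial, and convex subcomplexes are nonempty. For a convex subcomplex $C$, let $\cH(C)$ be the set of hyperplanes crossing $C$, and let $\pi_C\colon Y\to C$ be the nearest point projection.

The hyperplanes separating $\pi_Cx$ from $\pi_Cy$ are the members of $\cH(C)$ separating $x$ from $y$. If $C'$ is convex, then $\pi_CC'$ is convex with $\cH(\pi_CC')=\cH(C)\cap\cH(C')$. Either $\pi_CC'=C\cap C'$, or a hyperplane separates $C$ from $C'$. A convex subcomplex is determined by its set of hyperplanes and one of its vertices.

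\begin{defn}
A \emph{domain} is a set $Q$ of the form $\cH(C)$ with $C$ convex, and each such $C$ is a \emph{sheet} of $Q$. For a set $A$ of hyperplanes, $A^\perp$ is the set of hyperplanes crossing every member of $A$. Sets of the form $A^\perp$ are \emph{closed}. The \emph{depth} of $Y$ is the supremum of the lengths $n$ of chains $Q_0\supsetneq\dots\supsetneq Q_n$ of closed sets.
\end{defn}

The projections identify all sheets of $Q$ with one complex $Y_Q$, and give a map $\pi_Q\colon Y\to Y_Q$. The union of the sheets is a convex subcomplex
\[
\cP_Q\cong Y_Q\times Y_{Q^\perp},
\]
whose fibers in the second direction are sheets of $Q^\perp$. If $R\subset Q$ are domains, then each sheet of $Q$ contains a sheet of $R$.

The carrier of a hyperplane $h$ is bounded by two sheets of $h^\perp$, the \emph{combinatorial hyperplanes} of $h$. A convex subcomplex crossed by $h$ meets both. If $Y$ has finite depth, then each closed set is $A^\perp$ for a finite $A$, and so is a domain. The depth of a convex subcomplex is at most that of $Y$.

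\begin{lem}\label{lem:cc}
Let $G$ act freely and cocompactly on $Y$, and let $H\le G$ be \emph{convex-cocompact}, that is, let $H$ act cocompactly on a convex subcomplex $C$.
\begin{enumerate}
\item If $H'\le G$ acts cocompactly on a convex subcomplex $C'$, then $H\cap H'$ acts cocompactly on $\pi_CC'$.
\item $H$ is not conjugate in $G$ to a proper subgroup of itself.
\item The $H$-invariant sheets of $\cH(C)$ fall into finitely many classes such that, for $F,F'$ in one class, the projection $F\to F'$ is the restriction of an element of $G$ centralizing $H$.
\end{enumerate}
\end{lem}
\begin{proof}
Statement (1) is \cite[Lemma 2.8]{Fio}.

Statement (2) appears in \cite[Section 3]{LiCyc}; we recall the argument. Take $C$ minimal among $H$-invariant convex subcomplexes. If $gHg^{-1}\le H$, then minimality gives $\pi_{gC}C=gC$. So $\pi_C\circ g$ descends to a local isometry $f$ from the compact complex $H\backslash C$ to itself. Some power of $f$ is idempotent, and an idempotent local isometry of a connected complex is the identity. Hence $f$ is $\pi_1$-surjective, which means $gHg^{-1}=H$.

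For (3), each invariant sheet defines a combinatorial map $H\backslash C\to G\backslash Y$, and there are finitely many such maps. If $F$ and $F'$ define the same map, then the projection $F\to F'$ is the restriction of a deck transformation. It centralizes $H$ because the projection is $H$-equivariant and the action is free.
\end{proof}

\section{Special cube complexes}\label{sec:special}
\begin{defn}[\cite{HW08}]\label{def:special}
A nonpositively curved cube complex is \emph{special} if it has no self-crossing, one-sided or directly self-osculating hyperplane, and no inter-osculating pair of hyperplanes.
\end{defn}

We work with the following version in the universal cover.

\begin{defn}
A \emph{labeling} of $Y$ is a map $\lambda$ defined on $\cH(Y)$. Each edge carries the label of its dual hyperplane. Let $\Gamma$ be the graph on the set of labels in which the labels of crossing hyperplanes are adjacent. The labeling is \emph{special} if distinct edges at a vertex have distinct labels, and span a square whenever their labels are adjacent in $\Gamma$.
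\end{defn}

If $N$ acts freely and without inversions of hyperplanes, and the labeling by $N$-orbits is special, then $N\backslash Y$ is special.

For a set $\Xi$ of hyperplanes, a \emph{$\Xi$-component} is the subcomplex spanned by the vertices that can be reached from a given vertex by crossing only members of $\Xi$. It is convex. For a set $\Lambda$ of labels, a \emph{$\Lambda$-component} is a $\lambda^{-1}(\Lambda)$-component, and its domain is called a \emph{$\lambda$-domain}.

Let $W_\Gamma$ be the right-angled Coxeter group of $\Gamma$, and let $D_\Gamma$ be its Davis complex, a $\CAT(0)$ cube complex with vertex set $W_\Gamma$. We identify sets of labels with induced subgraphs. By a \emph{coset} we mean a convex subcomplex $wW_\Lambda$ with $\Lambda\subset\Gamma$. Combinatorial hyperplanes are cosets, and so is the projection of one coset to another. The sheets of $\cH(wW_\Lambda)$ are the cosets $wzW_\Lambda$, where $z$ is a word in the common neighbors of $\Lambda$. They all have stabilizer $wW_\Lambda w^{-1}$.

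If $\lambda$ is special, then reading labels along paths defines a local isometry $Y\to D_\Gamma$. We thereby regard $Y$ as a convex subcomplex of $D_\Gamma$. The $\Lambda$-components are the nonempty intersections $Y\cap wW_\Lambda$, and label-preserving automorphisms of $Y$ are restrictions of elements of $W_\Gamma$.

\begin{lem}\label{lem:label}
Let $\lambda$ be special. The $\lambda$-domains include each $h^\perp$ and are closed under finite intersections. Every sheet of a $\lambda$-domain $Q$ is a $\lambda(Q)$-component. In particular, if $R\subsetneq Q$ are $\lambda$-domains, then $\lambda(R)\subsetneq\lambda(Q)$.
\end{lem}
\begin{proof}
If a coset $F$ meets $Y$, then $\cH(Y\cap F)=\cH(Y)\cap\cH(F)$. If $F$ and $F'$ meet $Y$, then so does the coset $\pi_FF'$, by convexity of $Y$. This gives the first statement. Now let $Q=\cH(Y\cap F)$, where $F$ is a coset of $W_{\lambda(Q)}$. Any other sheet of $Q$ is reached by crossing hyperplanes whose labels are adjacent to all of $\lambda(Q)$. It therefore lies in a sheet $F'$ of $\cH(F)$, and it equals $Y\cap F'$ because $\cH(Y\cap F')=Q$.
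\end{proof}

\section{The chain condition}\label{sec:chain}
In this section $G$ acts freely and cocompactly on $Y$. For a set $A$ of hyperplanes, let $G_A$ be the subgroup preserving both halfspaces of each member of $A$. If $A$ is finite, then $G_A$ acts cocompactly on a sheet of $A^\perp$ by Lemma~\ref{lem:cc}(1).

\begin{defn}
The action satisfies the \emph{chain condition} if $G_{A_i}$ is eventually constant for every increasing sequence of finite sets $A_i\subset\cH(Y)$.
\end{defn}

The members of $A$ that are inverted by some element of $\bigcap_{h\in A}\stab(h)$ cross pairwise. So $G_A$ has index at most $2^{\dim Y}$ in this intersection, and the chain condition is equivalent to Theorem~\ref{thm:main}(4). Since indices stay bounded, it can also be checked in a finite index subgroup of $G$.

\begin{lem}\label{lem:chain}
If the hyperplane subgroups have finite stature, or if they are separable, then the chain condition holds.
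\end{lem}
\begin{proof}
Finite intersections of hyperplane subgroups are convex-cocompact, and are trivial or infinite. By Lemma~\ref{lem:cc}(2), distinct terms of a descending sequence of them are not conjugate. So finite stature implies the chain condition.

The argument for separability is similar to \cite[Proposition 3.11]{ShProd}. For each $h$, the elements $g$ for which the carriers of $h$ and $gh$ meet form finitely many double cosets of $\stab(h)$. After passing to a finite index normal subgroup, we may assume that these carriers meet only when $gh=h$.

Let $F$ be a sheet of a closed domain $Q$, and suppose that $x,gx\in F$. If $h\in Q^\perp$ is adjacent to $F$, then $h$ and $gh$ are both adjacent to $gx$. Hence $g$ sends the edge at $x$ dual to $h$ to the edge at $gx$ dual to $h$. Repeating this in the neighboring sheets shows that $g\in G_{Q^\perp}$. In particular $gF=F$.

Put $Q_i=A_i^\perp$. Since $G_{A_i}$ preserves a sheet of $Q_i$, it equals $G_{Q_i^\perp}$. Choose sheets $F_1\supset F_2\supset\cdots$ of the $Q_i$. Their images in $G\backslash Y$ are constant from some index $i$ on. If $j\ge i$ and $e$ is an edge of $F_i$ at a vertex of $F_j$, then $ge\subset F_j$ for some $g$. By the previous paragraph $gF_j=F_j$, so $e\subset F_j$. Thus $F_j=F_i$ and $G_{A_j}=G_{A_i}$.
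\end{proof}

The next lemma is related to the work of Hagen and Susse on factor systems \cite{HS}.

\begin{lem}\label{lem:finite}
Let $A_0$ be a finite set of hyperplanes, and suppose that the chain condition holds for sequences of sets containing $A_0$.
\begin{enumerate}
\item Each closed set $Q\subset A_0^\perp$ is a domain. The group $G_{Q^\perp}$ acts cocompactly on each sheet of $Q$, and $G_Q$ has finitely many orbits of sheets of $Q$.
\item The closed subsets of $A_0^\perp$ lie in finitely many $G$-orbits, and chains of them have bounded length.
\end{enumerate}
If $A_0=\emptyset$, then $Y$ has finite depth and each vertex lies in $\cP_Q$ for only finitely many closed $Q$.
\end{lem}
\begin{proof}
Let $A_0\subset A_1\subset\cdots$ be finite. Eventually $G_{A_i}$ is constant. From then on the $A_i^\perp$ are decreasing invariant sets with finitely many orbits, so they are eventually constant too. Exhausting $Q^\perp$ in this way, we find a finite $A$ with $A^\perp=Q$ and $G_A=G_{Q^\perp}$. This group preserves every sheet of $Q$, so (1) follows from Lemma~\ref{lem:cc}. We also see that there is no infinite descending chain of closed subsets of $A_0^\perp$, and that $\stab(Q)$ acts cocompactly on $\cP_Q$.

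Call $Q\cap k^\perp$ a \emph{child} of $Q$ if it differs from $Q$ and the carrier of $k$ meets $\cP_Q$. There are finitely many $\stab(Q)$-orbits of children. Every closed $R\subsetneq Q$ lies in a child. Indeed, choose $h\in R^\perp\setminus Q^\perp$. If the carrier of $h$ meets $\cP_Q$, take $k=h$. Otherwise take $k$ adjacent to $\cP_Q$ and separating it from $h$.

Build a rooted tree by starting at $A_0^\perp$ and repeatedly choosing orbit representatives of children. It is finite by K\"onig's lemma, and (2) follows by induction on its height. The last statement follows from (2) and the cocompactness of the $\cP_Q$.
\end{proof}

\section{Deep fillings}\label{sec:fill}
In this section $Y$ is a $\CAT(0)$ cube complex of depth at most $\sigma$.

\begin{defn}
A \emph{family} is a set $\cF$ of domains whose chains have bounded length, such that $Q\cap R\in\cF$ and $Q\cap h^\perp\in\cF$ for all $Q,R\in\cF$ and $h\in\cH(Y)$. For $Q\in\cF$, join two vertices of $Y_Q$ if they span an edge, or if the hyperplanes separating them lie in one member $R\subsetneq Q$ of $\cF$. Let $d_Q$ be the resulting graph metric. For subsets of $Y$, we compute $d_Q$ and $\diam_Q$ after applying $\pi_Q$.
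\end{defn}

The carrier of a hyperplane $h\in Q$ has $\diam_Q\le2$, since $Q\cap h^\perp\ne Q$. For convex $C$ we have
\begin{equation}\label{eq:meet}
\diam_QC\ge2\quad\Longrightarrow\quad C\cap\cP_Q\neq\emptyset .
\end{equation}
Indeed, a hyperplane $k$ separating $C$ from $\cP_Q$ is not in $Q^\perp$, and $Q\cap\cH(C)\subset Q\cap k^\perp$.

\begin{defn}
A \emph{filling} of $\cF$ consists of subgroups $N_Q\le\Aut(Y)$, for $Q\in\cF$, such that:
\begin{enumerate}
\item $N_Q$ preserves each sheet of $Q$, and hence the halfspaces of each member of $Q^\perp$;
\item $N_R\le N_Q$ whenever $R\subset Q$;
\item the group $N$ generated by all $N_Q$ acts without inversions, preserves $\cF$, and satisfies $nN_Qn^{-1}=N_{nQ}$ for $n\in N$.
\end{enumerate}
Put $N_Q^-=\langle N_R: R\subsetneq Q\rangle$. The filling is \emph{$r$-deep} if $d_Q(x,nx)>r$ for all $Q$, all $n\in N_Q\setminus N_Q^-$ and all vertices $x$. It is \emph{cocompact} if each $N_Q$ acts cocompactly on $Y_Q$. For a group $G\le\Aut(Y)$ preserving $\cF$, it is a \emph{$G$-filling} if $N\le G$ and $gN_Qg^{-1}=N_{gQ}$ for all $g\in G$.
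\end{defn}

\begin{defn}
Fix an $r$-deep filling. A convex subcomplex $C$ is \emph{admissible} if $N_Q$ preserves $C$ whenever $Q\subset\cH(C)$, and $\diam_QC\le1$ for all other $Q\in\cF$. We then put
\[
N[C]=\langle N_Q:Q\subset\cH(C)\rangle .
\]
Let $H\le\Aut(Y)$ preserve a convex subcomplex $C$. The pair $(C,H)$ is \emph{$r$-wide} if, whenever $\diam_QC\ge2$, every $n\in N_Q$ with $d_Q(C,nC)\le r$ lies in $N_Q^-(N_Q\cap H)$. We then put
\[
N[C,H]=\langle N_Q\cap H:\diam_QC\ge2\rangle .
\]
\end{defn}

A sheet $C$ of $Q\in\cF$ is admissible, with $N[C]=N_Q$. A sheet $C$ of $A^\perp$ is admissible, and $N[C]$ preserves the halfspaces of each member of $A$. Vertices and edges are admissible, with $N[C]=1$. A vertex together with the trivial group is a wide pair.

A \emph{polygon with holonomy $n\in N$} is a sequence $C_0,\dots,C_s$ of convex subcomplexes in which consecutive terms meet and $C_s$ meets $nC_0$.

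\begin{thm}\label{thm:lift}
Let $s\ge3$ and $r\ge r(\sigma,s):=33\sigma(s+2)+26$, and fix an $r$-deep filling. Let $C_0,\dots,C_s$ be a polygon with holonomy $n$, where $(C_0,H)$ is $r$-wide and $C_1,\dots,C_s$ are admissible. Then
\[
n=g_s\cdots g_1g_0\qquad\text{with } g_0\in N[C_0,H] \text{ and } g_j\in N[C_j]\text{ for }j\ge1 .
\]
\end{thm}

\begin{rmk}\label{rmk:close}
The theorem applies to shorter polygons, which can be padded with vertices. It says that the polygon can be \emph{closed up}: replacing each $C_j$ by $(g_{j-1}\cdots g_1)^{-1}C_j$ gives a polygon with trivial holonomy. A point $x\in C_j\cap C_{j+1}$ is replaced by $(g_j\cdots g_1)^{-1}x$. After a translation we may keep one term $C_j$ with $j\ge2$ in place. Then $C_{j-1}$ is unchanged as well, and $C_{j+1}$ is replaced by $g_j^{-1}C_{j+1}$.
\end{rmk}

Closing up polygons in this way is a familiar technique for rotating families \cite{DHS}, and nested relators occur in Wise's graded small cancellation theory \cite{Wise21}. The count in Step~4 below is in the spirit of the cubical accessibility arguments of Beeker and Lazarovich \cite{BL}.

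\begin{proof}[Proof of Theorem~\ref{thm:lift}]
The \emph{height} of $Q\in\cF$ is the greatest length of a chain in $\cF$ descending from $Q$. Consider vectors of natural numbers indexed by heights, ordered lexicographically with the greatest height first. Let $w(Q)$ be the basis vector of the height of $Q$. The \emph{complexity} $c(n)$ is the least value of $\sum w(Q_i)$ over expressions $n=n_1\cdots n_m$ with $n_i\in N_{Q_i}$. It is subadditive, and invariant under inversion and conjugation in $N$. In an expression realizing $c(n)$ we have $n_i\notin N_{Q_i}^-$.

We prove the theorem by induction on $c(n)$, together with the inequality
\begin{equation}\label{eq:supp}
c(g_1)+\dots+c(g_s)\le c(n),\quad\text{which is strict if } g_0\ne1 .
\end{equation}
A \emph{reduction} of the polygon is an element $g$ of one of two types:
\begin{itemize}
\item $g\in N[C_0,H]$ with $c(ng^{-1})<c(n)$;
\item $1\ne g\in N[C_j]$, for some $j\ge1$, with $c(g)+c(g^{-1}n)=c(n)$.
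\end{itemize}
Given the first type, apply induction to the same polygon with holonomy $ng^{-1}$. Given the second, apply it to $C_0,\dots,C_j,g^{-1}C_{j+1},\dots,g^{-1}C_s$, with holonomy $g^{-1}n$. In each case the theorem and \eqref{eq:supp} follow. So it suffices to find a reduction whenever $n\ne1$.

\emph{Pictures.} Let $n=n_1\cdots n_m$ realize $c(n)$. No $n_i$ fixes a vertex, and $N$ acts without inversions. By Haglund's theorem \cite{Hag}, $n_i$ translates a geodesic line, its \emph{axis}, in a sheet of $Q_i$. A \emph{picture} consists of:
\begin{itemize}
\item a disc $\Sigma$ with $m$ holes and a holonomy homomorphism $\pi_1\Sigma\to N$;
\item finitely many properly immersed arcs and circles in $\Sigma$, in general position;
\item an equivariant assignment of vertices of $Y$ to their complementary regions in the universal cover $\tS$, such that crossing a curve reads an edge, and circling a double point reads the boundary of a square.
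\end{itemize}
We require that some boundary line of $\tS$ over the $i$th hole has holonomy $n_i$ and reads such an axis. We also require that the outer boundary is divided into sides $0,\dots,s$, and has a base lift with holonomy $n$ whose $j$th side reads a path in $C_j$.

Pictures exist. Choose a path from a vertex $x\in C_0$ to $nx$ through $C_0,\dots,C_s$, and paths from $x$ to the axes. Fill the closed path given by $n=n_1\cdots n_m$ with a disc diagram, take its dual curves, and glue the two copies of each connecting path.

Each curve in $\tS$ carries a hyperplane, and curves that meet carry crossing hyperplanes. Each boundary line over a hole has a domain, namely the corresponding translate of $Q_i$. The holonomy $u$ of a simple loop is a product of conjugates of the $n_i^{\pm1}$ for the holes it encloses. By minimality of the expression,
\begin{equation}\label{eq:add}
c(u)=\sum_{i\text{ enclosed}}w(Q_i).
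\end{equation}
Suppose the loop is based on the outer boundary, is oriented like it, and is lifted from the base lift. Then also
\begin{equation}\label{eq:rest}
c(nu^{-1})=c(u^{-1}n)=c(n)-c(u).
\end{equation}

Assume that some polygon with nontrivial holonomy has no reduction. Choose one, and a picture for it, minimizing first $c(n)$ and then the number of double points. The theorem and \eqref{eq:supp} hold for holonomies of complexity less than $c(n)$.

\emph{Step 1: arcs in $\Sigma$ are simple.} First, $uh$ does not cross $h$ when $c(u)<c(n)$. Otherwise let $K$ be a combinatorial hyperplane of $h$ and choose $x\in K\cap u^{-1}K$. The polygon $\{x\},K$ shows that $u\in N[K]$, so $uh=h$.

A nonsimple arc contains a simple loop based at a double point. Its holonomy $u$ moves a hyperplane $h$ to one crossing $h$. Push the loop slightly into the disc it bounds. It then reads a path in a combinatorial hyperplane $K$ of $h$, followed by at most two edges. So it bounds a picture for a polygon consisting of a vertex, $K$, and these edges. This picture has fewer double points, so the polygon has a reduction $g$, necessarily in $N[K]$. Then $g^{-1}uh$ crosses $h$ and $c(g^{-1}u)<c(n)$, a contradiction.

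\emph{Step 2: loops along a hole.} Consider a simple loop that runs along an arc of a hole and does not enclose that hole. Let $u$ be the holonomy of a lift, and let $Q$ be the domain of the boundary line along which this lift runs. Then $c(u)<c(n)$. Apply the theorem to a polygon with holonomy $u$ whose $j$th term, $j\ge1$, is a sheet of $Q$. Assume one of the following:
\begin{itemize}
\item the initial term is a vertex;
\item the initial term is $(C_0,H)$, and the loop starts on the base lift of side $0$ and is oriented like the outer boundary.
\end{itemize}
We claim that the resulting factorization $u=g_s\cdots g_0$ has $g_j=g_0=1$.

Rerouting the loop around the other side of the hole gives a simple loop with holonomy $qu$, where $q\in N_Q$. By \eqref{eq:add}, $c(qu)=w(Q)+c(u)$. In $qug_0^{-1}$, move $g_j$ to the left, conjugating the factors it passes, and combine it with $q$. This gives
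\[
c(qug_0^{-1})\le w(Q)+\sum_{i\ne0,j}c(g_i).
\]
By \eqref{eq:supp}, the right side is less than $c(qu)$ unless $g_j=g_0=1$. A strict inequality is absurd if $g_0=1$. If $g_0\ne1$, it makes $g_0$ a reduction of the original polygon, by \eqref{eq:rest}. This proves the claim.

\emph{Step 3: marked arcs.} On the axis of $n_i$ choose successive vertices $x_1,\dots,x_{t+1}=n_ix_1$ with
\[
6\le d_{Q_i}(x_j,x_{j+1})\le11 .
\]
To do so, take steps of size $6$ until the distance to $n_ix_1$ is less than $12$. Here $t$ depends on $i$, and $11t>r$. Mark the edge of the axis following each of $x_1,\dots,x_t$, and extend the marking equivariantly. This marks $t$ arcs issuing from the $i$th hole.

The carriers of consecutive marked hyperplanes are at $d_{Q_i}$-distance at least $2$. So the marked hyperplanes along an axis are pairwise disjoint, and a convex subcomplex crossed by two consecutive ones has $\diam_{Q_i}\ge2$.

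Place a vertex on each hole at $x_1$, and at the $s+1$ corners of the outer boundary. These divide $\partial\Sigma$ into \emph{boundary edges}. Consider two consecutive marked arcs issuing from one boundary edge of $\tS$. Call the pair \emph{parallel} if both arcs end on the same boundary edge, and \emph{divergent} otherwise. We claim that a parallel pair ends on side $0$. Let it start on a line $\ell$ with domain $Q$, and let one of its arcs $\alpha$ carry the hyperplane $h$.

Suppose the pair ends on side $j\ge1$. We may assume it ends on the base lift. Then $Q\subset\cH(C_j)$ by admissibility. Since $\alpha$ is simple in $\Sigma$, the holonomy of $\ell$ is a reduction by \eqref{eq:rest}, a contradiction.

Suppose the pair ends on a line $\ell'$ over a hole, with domain $Q'$. Then $Q\subset Q'$. If the two holes are different, a simple loop around $\alpha$ and both holes has holonomy in $N_{Q'}$, contradicting \eqref{eq:add}.

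If the holes are the same, then $\alpha$ and an arc of the hole form a loop as in Step~2. Its holonomy $u$ carries the axis read by $\ell$ to the axis read by $\ell'$. As $Q\subset uQ$ and the heights agree, $uQ=Q$. So there is a polygon with holonomy $u$ consisting of a vertex of $\cP_Q$, a sheet of $Q^\perp$ and a sheet of $Q$. By Step~2, $u$ preserves the halfspaces of $h$. Hence $\ell$ and $\ell'$, with their boundary orientations, each cross $h$ once and in the same direction. But these crossings are the ends of $\alpha$, and the boundary of an oriented surface crosses the two ends of an arc in opposite directions. This proves the claim.

Next, two marked arcs from the same hole that end on the outer boundary are disjoint. Otherwise initial segments of them, together with an arc of the hole, form a loop as in Step~2, based at a double point. Lifting it, we find distinct marked hyperplanes $h,k$ of one axis such that $uh$ crosses $k$, where $u$ is the holonomy. Let $K_h,K_k$ be combinatorial hyperplanes of $h,k$, let $F$ be the sheet containing the axis, and let $x\in K_h\cap u^{-1}K_k$. Applied to the polygon $\{x\},K_h,F,K_k$, Step~2 gives $u=g_3g_1$ with $g_1h=h$ and $g_3k=k$. So $h$ crosses $k$, a contradiction.

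\emph{Step 4: counting divergent pairs.} Triangulate $\Sigma$ using only the chosen vertices. There are $3m+s-1$ triangles, and the dual graph of the triangulation of $\tS$ is a tree. A divergent pair involves three distinct boundary edges, because an axis crosses no hyperplane twice. These lie behind the three sides of a unique triangle. Assign the pair to that triangle and to the side behind which the pair starts.

Suppose that $M$ pairs $(\alpha_j,\beta_j)$ in $\tS$ are assigned to the same triangle and side. Number them so that their starting points occur in the order $\alpha_1,\beta_1,\alpha_2,\beta_2,\dots$ along the boundary behind that side. Since $\alpha_j$ and $\beta_j$ are disjoint, all the $\beta_j$ end behind the next side of the triangle, and all the $\alpha_j$ end behind the third. Hence $\beta_i$ crosses $\alpha_j$ whenever $i<j$.

Let $\alpha_j,\beta_j$ carry $h_j,k_j$. Then $h_j$ lies in $\{k_1,\dots,k_{j-1}\}^\perp$ but not in $\{k_1,\dots,k_j\}^\perp$. So $M\le\sigma$. Therefore $\Sigma$ contains at most $3\sigma(3m+s-1)$ divergent pairs, and some hole has at most $\kappa=3\sigma(s+2)$ of them.

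\emph{Step 5: finding a reduction.} At this hole, at most $\kappa+1$ of the $t>\kappa+2$ marked arcs belong to no parallel pair. Let $\gamma_1,\dots,\gamma_p$ be the others. By Step~3 they are disjoint simple arcs ending on side $0$, and we number them in order along that side. They then occur in the same cyclic order around the hole.

Lift them consecutively along one boundary line, with domain $Q$ and holonomy $q$. The lift of $\gamma_j$ ends on a lift of side $0$. Let $C^j$ be the corresponding translate of $C_0$. We have $\diam_QC^j\ge2$, so $C^j$ meets $\cP_Q$ by \eqref{eq:meet}.

The region between $\gamma_j$ and $\gamma_{j+1}$ is bounded by a loop as in Step~2. Translate so that the lift of $\gamma_{j+1}$ ends on the base lift. The holonomy $u$ of the loop then satisfies $C^{j+1}=C_0$ and $C^j=uC_0$. So $C_0$, a sheet of $Q^\perp$ and a sheet of $Q$ form a polygon with holonomy $u$. By Step~2, $u$ preserves the halfspaces of each member of $Q$. Hence $\pi_QC^j=\pi_QC^{j+1}$.

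Now translate so that the lift of $\gamma_1$ ends on the base lift. We have shown that the hyperplanes of all $p$ lifts cross $\pi_QC_0$. The next lift of $\gamma_1$ comes at most $\kappa+2$ marks after the lift of $\gamma_p$, and its hyperplane crosses $q^{\pm1}C_0$. Thus
\[
d_Q(C_0,qC_0)\le11(\kappa+2)+4\le r .
\]
By wideness, $qg^{-1}\in N_Q^-$ for some $g\in N_Q\cap H$. Then $c(qg^{-1})<c(q)$, so $g$ is a reduction by \eqref{eq:rest}. This contradiction completes the proof.
\end{proof}

\begin{cor}\label{cor:label}
For an $r(\sigma,3)$-deep filling, the labeling by $N$-orbits is special. If $C$ is admissible, then hyperplanes of $C$ with the same label lie in the same $N[C]$-orbit.
\end{cor}
\begin{proof}
Let $h,k$ be adjacent to a vertex $x$, with combinatorial hyperplanes $K_h,K_k$ through $x$. If $k=nh$, then $nx$ lies on an edge $e$ dual to $k$. The polygon $\{x\},K_k,e$ shows that $n$ fixes $k$, so $h=k$.

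If $h$ crosses $nk$, then the polygon $\{x\},K_h,nK_k$ gives $n=g_2g_1$, where $g_1$ fixes $h$ and $g_2$ fixes $nk$. So $g_1k=nk$ crosses $g_1h$, and $k$ crosses $h$.

Finally, if $h,nh\in\cH(C)$, choose $x\in C\cap K_h$. In the same way, the polygon $\{x\},C,nK_h$ gives $nh=g_1h$ with $g_1\in N[C]$.
\end{proof}

\section{Existence of deep fillings}\label{sec:exist}
\begin{prop}\label{prop:exist}
Let $G$ act on $Y$ freely, cocompactly and without inversions. Let $N\lhd G$, and suppose that the labeling $\lambda$ by $N$-orbits is special. Let $\cS$ be a $G$-invariant set of $\lambda$-domains, closed under passing to smaller $\lambda$-domains. Suppose that, for some $v$, each member of $\cS$ has a sheet meeting at most $v$ of the $N$-orbits of vertices. Then $\cS$ is a family, and for every $r$ it has a cocompact $r$-deep $G$-filling by subgroups of $N$.
\end{prop}

We obtain the filling from right-angled Coxeter groups. The induction on the number of generators is modeled on the construction of finite coset-acyclic groups by Otto \cite{Otto} and Auinger, Bitterlich and Otto \cite{ABO}, where no commutation relations are imposed. The action $*$ below is a form of the canonical completion of \cite{HW08}, or of Shepherd's imitator \cite{ShIm}.

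Fix $L,v,r\ge1$, and let $\Lambda$ range over graphs with at most $L$ vertices. The complex $D_\Lambda$ has depth at most $L$, and the domains of its cosets form a family. Write $d_\Lambda$ for the metric of the largest domain. If $|\Lambda|\ge2$, two vertices are $d_\Lambda$-adjacent exactly when they lie in a common proper coset.

A \emph{core} in $D_\Lambda$ is a pair $(C,H)$, where $C$ is convex and $H\le W_\Lambda$ preserves $C$ with at most $v$ orbits of vertices. A core is determined up to translation by the labeled graph $H\backslash C^{(1)}$, so there are finitely many up to translation. If $C$ meets a coset $F$, then $(C\cap F,H\cap\stab(F))$ is a core in $F$.

Define constants by downward induction:
\[
r_L=r,\qquad p_j=r_j+2v,\qquad r_{j-1}=r(L,2p_j+3).
\]
Note that $r_{j-1}\ge6p_j+15\ge r_j$.

\begin{lem}\label{lem:cox}
There are finite index normal subgroups $K_\Lambda\le[W_\Lambda,W_\Lambda]$ of $W_\Lambda$, invariant under isomorphisms of graphs, with the following properties. Let $K_\Lambda^-$ be the normal closure of the $K_{\Lambda'}$ with $\Lambda'\subsetneq\Lambda$. Then $K_\Lambda^-\le K_\Lambda$, and for each core $(C,H)$ in $D_\Lambda$,
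\begin{equation}\label{eq:core}
g\in K_\Lambda\ \text{ and }\ d_\Lambda(C,gC)\le r_{|\Lambda|}\quad\Longrightarrow\quad g\in K_\Lambda^-H .
\end{equation}
\end{lem}
\begin{proof}
We induct on $j=|\Lambda|$, with $K_\Lambda=1$ for $j\le1$. Once the smaller groups are defined, the quotient of the graph $(W_\Lambda,d_\Lambda)$ by $K_\Lambda^-$ is locally finite. So there is a number $b_\Lambda$ such that, for every core $(C,H)$, the $r_j$-neighborhood of $K_\Lambda^-C$ contains at most $b_\Lambda$ orbits of $K_\Lambda^-H$. We add the following to the induction hypothesis:
\begin{equation}\label{eq:small}
K_\Lambda\text{ acts trivially on every }W_\Lambda/K_\Lambda^-\text{-set with at most }b_\Lambda\text{ elements.}
\end{equation}

Let $j\ge2$, and write $W=W_\Lambda$, $K^-=K_\Lambda^-$ and $p=p_j$. To the domain $Q$ of a proper coset $wW_{\Lambda'}$ assign the group $N_Q=wK_{\Lambda'}w^{-1}$. This is a filling that generates $K^-$. By \eqref{eq:meet} and \eqref{eq:core} for smaller graphs, it is $r_{j-1}$-deep and every core is $r_{j-1}$-wide. So Theorem~\ref{thm:lift} applies with $s=2p+3$.

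It suffices to prove the following claim.

\emph{If $(C,H)$ is a core with $1\in C$, and $g\notin K^-H$ satisfies $d_\Lambda(1,g)\le p$, then some finite index subgroup of $W$ contains $K^-H$ but not $g$.}

Indeed, there are finitely many such cores, and finitely many such $g$ modulo $K^-$. Let $K_\Lambda/K^-$ be the intersection of all subgroups of index at most $b$ in $W/K^-$, where $b\ge2$ is large and depends only on $j$. Then \eqref{eq:small} holds, and none of these $g$ lies in $K_\Lambda H$. Every $g'$ with $d_\Lambda(C,g'C)\le r_j$ lies in some $HgH$ with $d_\Lambda(1,g)\le p$, so \eqref{eq:core} follows.

\emph{A finite action.} Put $J=K^-H$. Choose proper cosets $F_1,\dots,F_p$, with consecutive ones meeting, such that $1\in F_1$ and $g\in F_p$. Let $\Xi$ be the set of $J$-translates of hyperplanes crossing $C$ or some $F_i$. For $x\in W$ and $a\in\Lambda$, set
\[
x*a=\begin{cases}xa,&\text{if the edge $[x,xa]$ is dual to a member of $\Xi$,}\\ x,&\text{otherwise.}\end{cases}
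\]
Opposite edges of a square are dual to the same hyperplane, so this defines a right action of $W$. It commutes with left multiplication by $J$, and so descends to $J\backslash W$.

The orbit of the point $J$ is finite, since every edge dual to $\Xi$ lies within $d_\Lambda$-distance $p+1$ of $JC$. We have $1*u=u$ for $u\in H$, and $1*g=g$. So the stabilizer of the point $J$ contains $H$ but not $g$. It remains to show that each $K_{\Lambda'}$ with $\Lambda'\subsetneq\Lambda$ acts trivially on $J\backslash W$. We do this by induction on $|\Lambda'|$.

Let $F$ be a coset of $W_{\Lambda'}$, with domain $Q$. If $Q\cap\Xi=\emptyset$, then $W_{\Lambda'}$ acts trivially on $F$. If $Q\subset\Xi$, then it acts by right multiplication, and $K_{\Lambda'}\le K^-$ acts trivially on the image of $F$. Assume from now on that neither case holds.

\emph{Locating $Q\cap\Xi$.} We find a core $(C',H')$ in $F$, with $H'\le J$, such that the carriers in $F$ of all members of $Q\cap\Xi$ lie in the $(3p+7)$-neighborhood of $N_QC'$ for $d_Q$.

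Each $h\in Q\cap\Xi$ gives a sequence of successively meeting subcomplexes: a $K^-$-translate of $C$, at most $p$ $J$-translates of the $F_i$, a combinatorial hyperplane of $h$, and $F$. Fix $h_0\in Q\cap\Xi$. The sequence for $h_0$, followed by the reversed sequence for $h$, gives a polygon. Close it up as in Remark~\ref{rmk:close}, keeping $F$ in place. Its initial term is now a $K^-$-translate $C_h$ of $C$. The two terms next to $F$ are combinatorial hyperplanes of $h_0$ and of $q_hh$, for some $q_h\in N_Q$.

No term other than $C_h$ and $F$ is crossed by all of $Q$, because $Q\not\subset\Xi$ and $h_0,q_hh\in Q$. So these terms have $\diam_Q\le1$. Therefore the carriers of $h_0$ and $q_hh$ in $F$ both lie in the $(p+2)$-neighborhood of $\pi_FC_h$.

If every $C_h$ has $\diam_Q\le1$, let $C'$ be a vertex of $F$ adjacent to $h_0$, and let $H'=1$. Otherwise choose $C_h=kC$, $k\in K^-$, with $\diam_Q\ge2$, and put $C'=\pi_F(kC)$ and $H'=kHk^{-1}\cap\stab(F)$. This is a core by \eqref{eq:meet}.

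Any other $K^-$-translate of $C$ with $\diam_Q\ge2$ projects onto an $N_Q$-translate of $C'$. To see this, apply Theorem~\ref{thm:lift} to $kC$, a sheet of $Q^\perp$ and a sheet of $Q$. This gives the required bound when $\diam_QC_h\ge2$. When $\diam_QC_h\le1$, the carrier of $q_hh$ lies within $2p+5$ of the carrier of $h_0$, and hence within $3p+7$ of $C'$.

\emph{Bounding orbits.} Let $O\subset F$ be a $W_{\Lambda'}$-orbit of $*$ with more than one point. It is connected by edges dual to $\Xi$, so each of its vertices is within $3p+7$ of some $qC'$ with $q\in N_Q$. The translates $qC',q'C'$ belonging to adjacent vertices are at distance at most $6p+15\le r_{|\Lambda'|}$. By \eqref{eq:core} for $\Lambda'$, we get $qN_Q^-C'=q'N_Q^-C'$.

Thus $O$ lies in the $(3p+7)$-neighborhood of a single set $qN_Q^-C'$. Since $N_QH'\le J$, the image of $O$ in $J\backslash W$ has at most $b_{\Lambda'}$ elements. The group $K_{\Lambda'}^-$ acts trivially on it by induction, so $K_{\Lambda'}$ does by \eqref{eq:small}.
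\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
The sets $\lambda(Q)$, $Q\in\cS$, have size at most some $L$. So $\cS$ is a family by Lemma~\ref{lem:label}. Regard $Y\subset D_\Gamma$ and $N\le W_\Gamma$. For $Q\in\cS$, put $\Lambda=\lambda(Q)$, let $C=Y\cap wW_\Lambda$ be a sheet, and define
\[
N'_Q=N\cap wK_\Lambda w^{-1}.
\]
This does not depend on the choices. With $H=N\cap wW_\Lambda w^{-1}$, the pair $(C,H)$ is a core in $wW_\Lambda$. The group $G$ permutes the labels by automorphisms of $\Gamma$. So the $N_Q'$ form a cocompact $G$-filling.

To check deepness we may assume $w=1$ and $|\Lambda|\ge2$. Let $n\in N'_Q$ and $x\in C$ satisfy $d_Q(x,nx)\le r$. Then $d_\Lambda(x,nx)\le r$ by Lemma~\ref{lem:label}, so $n\in K_\Lambda^-$ by \eqref{eq:core} for the core $(\{x\},1)$.

Apply Theorem~\ref{thm:lift} in $D_\Lambda$ to the polygon whose only term is $(C,H)$. It writes $n$ as a product of elements of groups $H\cap uK_{\Lambda'}u^{-1}$, where $\Lambda'\subsetneq\Lambda$ and $C\cap uW_{\Lambda'}$ has $d_{\Lambda'}$-diameter at least $2$. The domain $R\subsetneq Q$ of this intersection then has $\lambda(R)=\Lambda'$, so the group is $N'_R$. Hence $n\in (N'_Q)^-$.
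\end{proof}

\section{Hyperbolic quotients}\label{sec:hyp}
Let $G$ act freely and cocompactly on a $\CAT(0)$ cube complex $Z$ of depth at most $\sigma$. Let $\lambda$ be a special labeling whose fibers are permuted by $G$. Let $\Delta$ be a locally finite $G$-invariant simplicial graph on the labels, in which $\lambda(\{h\}\cup h^\perp)$ is a clique for each $h$. A \emph{clique component} is a $\Lambda$-component with $\Lambda$ a clique of $\Delta$. The domains of clique components form a family $\cF$.

\begin{prop}\label{prop:hyp}
There is $r$, depending only on $\sigma$, such that the following holds. If $N$ is generated by a cocompact $r$-deep $G$-filling of $\cF$ and preserves labels, then $G/N$ is hyperbolic and virtually compact special. In particular, $G/N$ is residually finite.
\end{prop}

We use the following results.
\begin{enumerate}
\item[(a)] For each $\delta$ there are $s$ and $\delta'$ such that a connected graph is $\delta'$-hyperbolic whenever its geodesic triangles of perimeter at most $s$ are $\delta$-slim and its fundamental group is normally generated by loops of length at most $3$. This is a case of Gromov's local-to-global theorem \cite[Theorem A.1]{Cou}.
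\item[(b)] Let a hyperbolic group act properly and cocompactly on a connected graph. Suppose it preserves a collection of walls, that is, partitions of the vertices in two, with finitely many orbits. If each wall stabilizer is quasiconvex and has finitely many orbits of edges crossing the wall, then the action on the dual cube complex is cocompact \cite{Sag}, \cite[Lemma 7.2]{HrW}.
\item[(c)] A hyperbolic group acting properly and cocompactly on a $\CAT(0)$ cube complex is virtually compact special \cite[Theorem 1.1]{Agol}.
\end{enumerate}

\begin{proof}
We take $r=r(\sigma,s)$ for a sufficiently large universal constant $s$. Let $\dot Z$ be the graph joining two vertices of $Z$ when they lie in a common clique component. Let $\bar Z$ be its simplicial quotient by $N$, and let $Z'=N\backslash Z^{(1)}$, a labeled graph with the same vertices as $\bar Z$.

Each vertex lies in finitely many clique components, and these have finite images. So $\bar Z$ is locally finite, and $G/N$ acts freely on its vertices with finitely many orbits. The labels of a square form a clique, and $N$ is generated by elements preserving clique components. Therefore
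\begin{equation}\label{eq:pi1}
\pi_1Z'\text{ is normally generated by loops whose labels form a clique.}
\end{equation}

Let $\Xi$ be an $N$-invariant set of hyperplanes such that, within each clique component, membership in $\Xi$ depends only on the label. Then every $\Xi$-component $C$ is admissible. Indeed, if $Q\subset\cH(C)$, then $N_Q$ preserves $\Xi$ and a sheet of $Q$ in $C$, so it preserves $C$. If $\diam_QC\ge2$, then $C$ meets a sheet $F$ of $Q$ in a clique component, which must be all of $F$.

\emph{Hyperbolicity:} We first treat $\dot Z$, by the argument used for contact graphs \cite{Hagen}. Let $\gamma$ be a geodesic of $Z$, and let $\eta$ be a path in $\dot Z$ with the same endpoints. Each hyperplane crossed by $\gamma$ separates two consecutive vertices of $\eta$, and its carrier lies in a clique component. So $\gamma$ lies in the $2$-neighborhood of $\eta$. If $\eta$ is a geodesic, connectedness of $\gamma$ then puts $\eta$ in the $4$-neighborhood of $\gamma$. Hence triangles in $\dot Z$ are slim with a universal constant.

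By Remark~\ref{rmk:close}, each closed path of length at most $s$ in $\bar Z$ has a closed lift to $\dot Z$. Lifts of geodesics are geodesics, so short triangles in $\bar Z$ are uniformly slim. By \eqref{eq:pi1}, $\pi_1\bar Z$ is normally generated by loops of length $3$. So $\bar Z$ is hyperbolic by (a), with a universal constant. Thus $G/N$ is hyperbolic.

\emph{Quasiconvexity:} Let $C$ be a $\Lambda$-component for any set $\Lambda$ of labels, with image $\bar C$. By Remark~\ref{rmk:close}, a path of length less than $s$ in $\bar Z$ with endpoints in $\bar C$ has a lift with both endpoints in $C$. The map $\pi_C$ is $1$-Lipschitz on $\dot Z$, so the endpoints are joined by a path in $\bar C$ that is no longer. Thus geodesics of the subgraph spanned by $\bar C$ are $(s-1)$-local geodesics of $\bar Z$. For large $s$ they are uniform quasigeodesics \cite[Theorem III.H.1.13]{BH}, so $\bar C$ is quasiconvex.

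\emph{Walls:} Take links and stars in $\Delta$. For a label $a$ and a $\lk(a)$-component $U$ of $Z'$, let $\partial_aU$ be the set of edges labeled $a$ with exactly one endpoint in $U$. We keep only the pairs $(a,U)$ with $\partial_aU\neq\emptyset$.

A loop whose labels form a clique containing $a$ enters and leaves $U$ exactly through $\partial_aU$. By \eqref{eq:pi1}, every loop of $Z'$ therefore crosses $\partial_aU$ an even number of times. So $\partial_aU$ is the set of edges crossing a wall.

If $y\in U$, then some label at $y$ lies in $\st(a)$. So each vertex belongs to finitely many pairs $(a,U)$. Hence there are finitely many orbits of pairs, and the stabilizer of $(a,U)$ acts cocompactly on $U$ and on $\partial_aU$. Since $U$ is quasiconvex, (b) shows that $G/N$ acts cocompactly on the dual cube complex.

\emph{Properness:} A \emph{class} is a nonempty set consisting of all edges labeled $a$ in one $\st(a)$-component of $Z'$. The classes partition the edges, and each $\partial_aU$ lies in one class.

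Suppose $y,y'$ are joined by a path using a set $\Omega_1$ of classes, and by another using a set $\Omega_2$. The preimage of $\Omega_i$ in $Z$ is dual to a set $\Xi$ of the kind considered above. So the two paths give a polygon with two admissible terms. After closing it up, lifts of $y$ and $y'$ lie in the intersection of these two convex terms. Thus $y,y'$ are joined by a path using $\Omega_1\cap\Omega_2$. It follows that there is a least set $\Omega(y,y')$ of classes that suffices to join $y$ to $y'$.

Let $\omega\in\Omega(y,y')$ have label $a$. The component $E$ of $Z'\setminus\omega$ containing $y$ does not contain $y'$. Modulo $2$, the set of edges leaving $E$ is a sum of sets $\partial_aU\subset\omega$, so one of these walls separates $y$ from $y'$. Hence at least $|\Omega(y,y')|$ walls separate $y$ from $y'$.

We show by induction that
\[
d_{\bar Z}(y,y')\le3^{|\Omega(y,y')|}.
\]
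If the labels of $\Omega(y,y')$ form a clique, the distance is at most $1$. Otherwise choose $\omega,\omega'\in\Omega(y,y')$ with distinct nonadjacent labels $a,b$. On a path using $\Omega(y,y')$, let $z$ be the start of the first edge in $\omega'$, and let $z'$ be the end of the last. Then $\Omega(y,z)$ and $\Omega(z',y')$ omit $\omega'$. Also $\Omega(z,z')$ omits $\omega$, since $z$ and $z'$ lie in one $\st(b)$-component. All three are proper subsets of $\Omega(y,y')$, and the bound follows.

So the action on the dual cube complex is proper, and (c) completes the proof.
\end{proof}

\section{Virtual specialness of cube complexes with finite stature}\label{sec:main}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition (1) implies (2) by \cite[Corollary 7.9]{HW08}, and it implies (3) by \cite[Theorem 6.12]{HuW24}. Each of (2) and (3) implies (4) by Lemma~\ref{lem:chain}. We prove that (4) implies (1).

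Let $G=\pi_1X$, and let $Y$ be the cubical subdivision of the universal cover $\widetilde X$. Then $G$ acts on $Y$ without inversions. The groups $G_h$ are the same for $Y$ and $\widetilde X$, so the chain condition holds for $Y$.

It suffices to find a finite index subgroup $N\lhd G$ whose orbits give a special labeling of $Y$. Indeed, a one-sided hyperplane of $N\backslash\widetilde X$ would give two edges with the same label at the midpoint of an edge. Each of the other three configurations would violate specialness of the labeling at a vertex of $\widetilde X$.

By Lemma~\ref{lem:finite}, $Y$ has finite depth $\sigma$ and finitely many orbits of closed sets. Fix $r\ge r(\sigma,3)$ as in Proposition~\ref{prop:hyp}. Consider $G$-invariant collections $\cL$ of closed sets that contain all closed subsets of their members. Call $\cL$ \emph{filled} if it lies in a $G$-invariant family that has a cocompact $r$-deep $G$-filling.

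The collection $\{\emptyset\}$ is filled. If the collection of all closed sets is filled, then the group generated by the filling acts cocompactly on $Y$, because $\cH(Y)$ is closed. Corollary~\ref{cor:label} then finishes the proof. So let $\cL$ be filled, and let $P$ be a minimal closed set outside $\cL$. We show that $\cL\cup GP$ is filled.

\emph{A graph on the labels.} Let $N\lhd G$ be generated by the given filling, and let $\lambda$ be the labeling by $N$-orbits. It is special by Corollary~\ref{cor:label}. Fix a sheet $Z$ of $P$. Define a $\stab(P)$-invariant graph $\Delta$ on $\lambda(P)$ as follows. Two labels are adjacent if they label crossing members of $P$, or if both lie in $\lambda(Q)$ for a closed set $Q\subsetneq P$.

We check that $\Delta$ is locally finite. Let $h\in P$. Since $P\cap h^\perp\in\cL$, the edges of $Z$ dual to $h$ lie in finitely many $N[Z]$-orbits. By Corollary~\ref{cor:label}, so do all edges of $Z$ labeled $\lambda(h)$. Each closed $Q\subsetneq P$ with $\lambda(h)\in\lambda(Q)$ has a sheet containing such an edge. By Lemma~\ref{lem:finite}, these $Q$ lie in finitely many $N[Z]$-orbits. Each has finitely many labels, as does $P\cap h^\perp$. So $\lambda(h)$ has finitely many neighbors. All these bounds are uniform in $h$, since $G_{P^\perp}$ acts cocompactly on $Z$.

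\emph{Filling the small domains.} Call a $\lambda$-domain $R$ \emph{small} if it lies in a member of $\cL$, or if some translate $gR$ lies in $P$ and $\lambda(gR)$ is a clique of $\Delta$. The set $\cS$ of small domains contains $\cL$ by Lemma~\ref{lem:label}. By the previous paragraph, it satisfies the hypotheses of Proposition~\ref{prop:exist}. So it has a cocompact $r$-deep $G$-filling $(N'_R)$ with $N'_R\le N$. If $P$ is small, we are done.

\emph{Filling $P$.} Otherwise no translate of $P$ lies in a small domain. Distinct translates of $P$ intersect in members of $\cL$, so $\cS\cup GP$ is a family. For the same reason, the small domains in $P$ are exactly the domains of the clique components of $Z$.

Let $M$ be generated by the $N'_R$ with $R\subset P$ small. Then $M\le G_{P^\perp}$, since $P^\perp\subset R^\perp$. Apply Proposition~\ref{prop:hyp} to the action of $G_{P^\perp}$ on $Z$. It shows that $\Pi=G_{P^\perp}/M$ is finitely generated and residually finite.

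The metric $d_P$ is that of $\dot Z$, and $\Pi$ acts freely and cocompactly on the vertices of the locally finite graph $M\backslash\dot Z$. So only finitely many conjugacy classes of nontrivial elements of $\Pi$ move some vertex by at most $r$. Choose a characteristic finite index subgroup of $\Pi$ avoiding them, and let $N'_P\le G_{P^\perp}$ be its preimage.

The group $\stab(P)$ normalizes $G_{P^\perp}$ and $M$, and hence $N'_P$. Setting $N'_{gP}=gN'_Pg^{-1}$ therefore gives a cocompact $r$-deep $G$-filling of $\cS\cup GP$. So $\cL\cup GP$ is filled.
\end{proof}

\section{Graphs of cube complexes}\label{sec:graph}
A cube complex $X$ \emph{splits as a graph of cube complexes} if it is built from connected nonpositively curved vertex spaces $X_v$ and thickened edge spaces $X_e\times[0,1]$, attached by local isometries. Such an $X$ is nonpositively curved. Let $Y$ be its universal cover, let $G=\pi_1X$, and let $\cT$ be the Bass--Serre tree.

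Each vertex $u$ of $\cT$ corresponds to a convex subcomplex $Y_u$, and each edge to a \emph{vertical} hyperplane. Every other hyperplane $h$ is \emph{horizontal}. It crosses $Y_u$ exactly for $u$ in a nonempty subtree $\cT_h$, and it crosses the vertical hyperplanes of the edges of $\cT_h$. We write $\Fix(S)$ for the pointwise stabilizer of a subtree $S$. When $X$ is compact and $S$ is finite, $\Fix(S)$ is convex-cocompact by Lemma~\ref{lem:cc}(1).

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Condition (1) implies (2) by \cite[Theorem 6.12]{HuW24}, and (2) implies (3) by Lemma~\ref{lem:cc}(2). Assume (3), and let $A_1\subset A_2\subset\cdots$ be finite sets of hyperplanes. By Theorem~\ref{thm:main}, it suffices to show that $G_{A_i}$ is eventually constant.

\emph{Case 1: some $G_{A_i}$ fixes a vertex $v$ of $\cT$.} Let $S_i$ be the smallest subtree that contains $v$, contains the edges of the vertical members of $A_i$, and meets $\cT_h$ for each horizontal $h\in A_i$. For large $i$ we have $G_{A_i}\le\Fix(S_i)$, and $H=\Fix(S_i)$ does not depend on $i$. Thus $G_{A_i}$ is the intersection of $H$ with the groups $G_h$ for horizontal $h\in A_i$. Each such $h$ crosses some $Y_u$ with $u$ fixed by $H$.

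Let $C$ be a minimal $H$-invariant convex subcomplex on which $H$ acts cocompactly. If $H$ fixes $u$, then $\pi_CY_u=C$ by minimality. So $Y_u$ contains an $H$-invariant sheet of $\cH(C)$. By Lemma~\ref{lem:cc}(3), the vertices fixed by $H$ form finitely many orbits under the centralizer of $H$. Let $u_1,\dots,u_p$ be representatives.

Translating $h$ by an element of this centralizer does not change $H\cap G_h$. Hence, for large $i$,
\[
G_{A_i}=H\cap\bigcap_{l=1}^p\bigl(\stab(u_l)\cap G_{B_{l,i}}\bigr),
\]
where $B_{l,i}$ is an increasing sequence of finite subsets of $\cH(Y_{u_l})$. The vertex spaces are virtually special, so they satisfy the chain condition. Each of the $p$ terms is therefore eventually constant.

\emph{Case 2: no $G_{A_i}$ fixes a vertex.} Then all members of $A_i$ are horizontal. Being finitely generated, $G_{A_i}$ contains an element acting hyperbolically on $\cT$. Its axis lies in $\cT_h$ for each $h\in A_i$, so $A_i^\perp$ contains a vertical hyperplane $k_i$. The closed sets $Q_i=A_i^{\perp\perp}$ satisfy $Q_1\subset\dots\subset Q_i\subset k_i^\perp$.

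By Case~1, Lemma~\ref{lem:finite} applies with $A_0=\{k\}$ for each vertical $k$. There are finitely many orbits of vertical hyperplanes, so these chains have uniformly bounded length. Hence $Q_i=Q$ for large $i$.

For such $i$ we have $G_Q\le G_{A_i}$, and $G_{A_i}$ preserves a sheet of $A_i^\perp=Q^\perp$. By Lemma~\ref{lem:finite}(1), $G_Q$ acts cocompactly on $Y_{Q^\perp}$, and hence on this sheet. So $G_Q$ has finite index in $G_{A_i}$, and the sequence is eventually constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:malnormal}]
Finite height means that sufficiently many distinct edges of $\cT$ in one orbit have finite common stabilizer. Since $G$ is torsion-free, $\Fix(S)$ is trivial once $S$ has enough edges. So condition (3) of Theorem~\ref{thm:graph} holds.
\end{proof}

\section{Remarks on doubles}\label{sec:double}
\begin{proof}[Proof of Corollary~\ref{cor:double}]
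The subgroup $H$ is the equalizer of the two inclusions $G\to G*_HG$. If the double is residually finite, then $H$ is closed in the profinite topology of $G$. So Theorem~\ref{thm:main} gives one direction. Conversely, $G*_HG$ is the fundamental group of two copies of $X$ joined along a thickened immersed hyperplane carrier. If $X$ is virtually special, then so is this complex by Theorem~\ref{thm:Li}, and its fundamental group is residually finite.
\end{proof}

\begin{rmk}\label{rmk:Li}
Li notes in \cite[Section 8]{LiDouble} that finite stature can be checked directly in the setting of Theorem~\ref{thm:Li}. For condition (3) of Theorem~\ref{thm:graph} the check is short. After passing to a finite cover, there is a retraction $\rho$ onto a vertex group that is injective on every vertex stabilizer \cite[Lemmas 5.3 and 6.5]{LiDouble}. For a finite subtree $S$ with at least one edge, $\rho$ maps $\Fix(S)$ isomorphically onto $\bigcap_{e\subset S}\rho(\Fix(e))$. These are finite intersections of conjugates of finitely many convex-cocompact subgroups of a virtually special group, so they lie in finitely many conjugacy classes \cite[Section 3]{LiCyc}. Lemma~\ref{lem:cc}(2) now gives condition (3).
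\end{rmk}

\end{document}
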